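# Exotic stable Hamiltonian structures

Claude

*Autonomous unpublished manuscript*

We construct invariants of exact stable Hamiltonian structures under stable homotopy. They show that the sphere $S^{19}$, like every other closed almost contact manifold of dimension 19, carries in each formal class infinitely many stable homotopy classes that contain no contact form. In each dimension $4p-1\ge 11$ such a class exists on some simply connected manifold. No member of these classes has zero entropy, is Morse, or embeds as a hypersurface in Euclidean space. The invariants count hypersurfaces on which the Reeb flow is a Weyl chamber flow of zero action.

## 1 Introduction

Stable Hamiltonian structures go back to Hofer and Zehnder [HZ], and they are the setting of the compactness theorem of symplectic field theory [BEHWZ]. Their classification up to homotopy was begun by Cieliebak and Volkov [CV]. This paper concerns exact structures, the case closest to contact topology and the only one that occurs on spheres. Throughout, $M$ is a closed connected oriented manifold of dimension $2n-1$.

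**Definition.** An *almost contact structure* on $M$ is a 2-form $\omega$ of maximal rank, and its homotopy class among such forms is its *formal class*. If $\omega$ is closed, it is a *Hamiltonian structure (HS)*. A *stable Hamiltonian structure (SHS)* is a HS $\omega$ together with a 1-form $\lambda$ satisfying
$$\lambda\wedge\omega^{n-1}>0,\qquad \ker\omega\subset\ker d\lambda .$$
Its *Reeb field* $R$ is given by $i_R\omega=0$ and $\lambda(R)=1$. We call the SHS *exact* if $\omega$ is exact, and *contact* if $\omega=\pm d\lambda$. A *stable homotopy* is a smooth path of SHS along which $[\omega]$ is constant.

**Contact structures and the h-principle.** Hamiltonian structures satisfy the h-principle [McD], and every formal class contains a contact SHS [BEM]. This leaves two questions about exact SHS. Are they determined up to stable homotopy by their formal class? Is each of them stably homotopic to a contact one?

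Cieliebak and Volkov show that on $S^3$ the map from homotopy classes of positive contact forms to stable homotopy classes is not bijective. Their arguments for non-surjectivity and for the failure of the h-principle are conditional on symplectic field theory being a stable homotopy invariant, and their candidates are contact forms of one sign or the other. Rabinowitz Floer homology gives unconditional obstructions, but only to tame homotopies inside a fixed symplectic manifold [CFP].

We answer both questions in the negative.

**Theorem 1.1 (cf. Section 6.3).** *Let $\dim M=19$, for example $M=S^{19}$. Every formal class on $M$ contains infinitely many exact SHS, none of which is stably homotopic to a contact SHS, and no two of which are stably homotopic, even after applying a diffeomorphism.*

**Theorem 1.2 (cf. Section 6.2).** *For each $p\ge3$ there is a closed simply connected contact manifold of dimension $4p-1$ whose formal class contains an exact SHS that is not stably homotopic to any contact SHS.*

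**Walls.** In dimension three, positive and negative contact regions are joined along families of invariant 2-tori [CV]. We replace the torus by the phase space $\Sigma_\Gamma$ of a Weyl chamber flow, where $\Gamma$ is a cocompact lattice in a simple Lie group with restricted root system $B_2$. On the way from a positive to a negative region one crosses a copy of $\Sigma_\Gamma$ on which the Reeb flow has zero action. We call it a *wall*. Our main result is that a single wall cannot be removed.

**Theorem 1.3 (cf. Theorem 5.1).** *Counting walls defines a number $w_\Gamma(\omega,\lambda)\in\mathbb Z/2$ for every exact SHS in dimension $\dim\Sigma_\Gamma+1$. This number is invariant under stable homotopies and diffeomorphisms, and it vanishes for contact SHS.*

No genericity, tameness or symmetry is assumed of the homotopy.

**Dynamics and embeddability.** It is known that certain SHS cannot be approximated by *Morse* ones, i.e. ones whose closed orbits are all nondegenerate [CV, CG]. It is also known that the class of the standard $S^3$ has a member which does not embed in $\mathbb R^4$ [CV]. For our examples, statements of this kind hold for an entire stable homotopy class.

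**Theorem 1.4 (cf. Section 5.2).** *Let $(\omega,\lambda)$ be an exact SHS with $w_\Gamma(\omega,\lambda)\neq0$. Then:*

*(a) the Reeb flow has positive topological entropy;*

*(b) there are 2-tori foliated by closed Reeb orbits, so $(\omega,\lambda)$ is not Morse;*

*(c) no embedding $M\hookrightarrow\mathbb R^{2n}$ pulls back the standard symplectic form to $\omega$.*

**Method.** The eigenvalues of $d\lambda$ relative to $\omega$ are first integrals of $R$. Cieliebak and Volkov used this in dimension three to make invariant tori persist, and Cardona and Gironella [CG] used it in higher dimensions. In Section 3 we combine it with the local rigidity theorem of Katok and Spatzier [KS] to continue a wall for a short time.

The main work is the compactness theorem of Section 4, which says that a wall cannot degenerate in finite time. There Stokes' theorem bounds the algebraic parameters of a wall. Its parametrization is controlled by a connection built from the eigenspaces, in the spirit of Kanai's connection for Anosov flows [Ka].

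The method reaches only the dimensions $4p-1\geq 11$. The further restriction in Theorem 1.1 is topological: in dimension 19 we can embed $\Sigma_\Gamma$ in a ball.

**Question 1.5.** Does Theorem 1.1 hold in all large odd dimensions? Is every SHS on $S^5$ stably homotopic to a contact one?

## 2 Background on Weyl chamber flows

### 2.1 Invariant forms

Let $G$ be a connected simple real Lie group with trivial centre whose restricted root system has type $B_2$. Fix a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ with maximal compact subgroup $K$, and a maximal abelian subspace $\mathfrak a\cong\mathbb R^2$ of $\mathfrak p$. Put $A=\exp\mathfrak a$ and let $K_0$ be the centralizer of $A$ in $K$.

The Killing form $\kappa$ restricts to a scalar product $\langle\ ,\ \rangle$ on $\mathfrak a$, by which we regard roots as elements of $\mathfrak a$. A vector in $\mathfrak a$ is *regular* if it is orthogonal to no root. We have
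$$\mathfrak g=\mathfrak k_0\oplus\mathfrak a\oplus E,\qquad E=\bigoplus E_\gamma,\qquad E_\gamma=\mathfrak g_\gamma\oplus\mathfrak g_{-\gamma},$$
where the sum runs over the four pairs of roots $\pm\gamma$. Write $\dim E=2d$ and fix a $K$-invariant Euclidean norm on $\mathfrak g$. We use the following standard facts.

**(R1)** Every root is orthogonal to another root. Hence roots are not regular, and a nonzero vector orthogonal to a regular vector is regular.

**(R2)** For each root $\gamma$ there is a base $\{\alpha,\beta\}$ of the root system containing neither $\gamma$ nor $-\gamma$. For any base, $\langle\alpha,\beta\rangle\ne0$, the difference $\alpha-\beta$ is not a root, and $E_\alpha\oplus E_\beta$ generates $\mathfrak g$.

**(R3)** Twice a root is not a root. For $u\in\mathfrak g_\gamma$ and $v\in\mathfrak g_{-\gamma}$ we have $[u,v]\equiv\kappa(u,v)\gamma$ modulo $\mathfrak k_0$, and
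$$|[u,[u,v]]|\ge c|u|^2|v|$$
with a constant $c>0$. The inequality holds because $u\neq 0$ is the raising element of an $\mathfrak{sl}_2$-triple for which $v$ has weight $-2$.

Let $\Gamma\subset G$ be a torsion free cocompact lattice; such lattices exist by [Bo]. Set
$$\Sigma=\Sigma_\Gamma:=\Gamma\backslash G/K_0,\qquad B=B_\Gamma:=\Gamma\backslash G/K .$$
These are closed connected manifolds of dimensions $2d+2$ and $d+2$. From now on $\dim M=2d+3$. For $\mathfrak g=\mathfrak{so}(2,p)$ with $p\ge3$ this equals $4p-1$, and for $G=SO(5,\mathbb C)$ it equals $19$.

Elements of $\mathfrak g$ define vector fields on $\Gamma\backslash G$. A vector field on $\Sigma$ is a $K_0$-equivariant function $\Gamma\backslash G\to\mathfrak a\oplus E$. In these terms the bracket of vector fields is
$$[u,v]=u\cdot v-v\cdot u+[u,v]_{\mathfrak g}\mod\mathfrak k_0, \tag{1}$$
where $u\cdot v$ is the derivative of $v$ along $u$.

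For $h\in\mathfrak a$ let $\theta_h$ be the 1-form on $\Sigma$ that equals $\langle h,\cdot\rangle$ on $\mathfrak a$ and vanishes on $E$. Then
$$d\theta_h(u,v)=-\langle h,\gamma\rangle\,\kappa(u,v),\qquad u\in\mathfrak g_\gamma,\ v\in\mathfrak g_{-\gamma}, \tag{2}$$
and all other components of $d\theta_h$ vanish. In particular $\ker d\theta_h=\mathfrak a$ if and only if $h$ is regular.

A 1-form $\mu$ on $\Sigma$ has an *average* $\bar\mu\in\mathfrak g^*$. It is obtained by pulling $\mu$ back to $\Gamma\backslash G$ and integrating $\mu(Y)$, $Y\in\mathfrak g$, against the Haar probability measure. It vanishes on $\mathfrak k_0$, and the integral of $d\mu(Y,Z)$ is $-\bar\mu([Y,Z])$. Since $E=[\mathfrak a,E]$, we obtain:

**(Av)** If $d\mu$ has constant coefficients on $\Gamma\backslash G$ and $\mathfrak a\subset\ker d\mu$, then $\bar\mu=\theta_h$ and $d\mu=d\theta_h$ for a unique $h\in\mathfrak a$.

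### 2.2 Ergodicity and rigidity

The right action of $A$ on $\Sigma$ is the *Weyl chamber flow*. The time $t$ map of $\nu\in\mathfrak a$ multiplies $\mathfrak g_\gamma$ by $e^{-t\langle\nu,\gamma\rangle}$. So the flow of $\nu$ is hyperbolic on $T\Sigma/\mathfrak a$ exactly when $\nu$ is regular.

By Moore's theorem [Moo], every $\nu\ne0$ acts ergodically on $\Gamma\backslash G$. In particular, its continuous first integrals are constant.

**Theorem 2.1 (Katok–Spatzier [KS]).** *Every smooth $\mathbb R^2$-action on $\Sigma$ that is sufficiently $C^1$-close to the Weyl chamber flow is smoothly conjugate to it, up to a linear automorphism of $\mathbb R^2$.*

### 2.3 Homogeneous Hamiltonian structures on $I\times\Sigma$

The following model imitates the $T^2$-invariant structures of [CV]. Fix an open Weyl chamber $\mathcal C\subset\mathfrak a$. Let $I$ be a compact interval with $0$ in its interior, and orient $I\times\Sigma$. An immersion $h:I\to\mathcal C$ defines a HS
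$$\omega_h:=d(\theta_{h(s)})=ds\wedge\theta_{h'(s)}+d_\Sigma\theta_{h(s)},$$
whose kernel is the line $h'(s)^\perp\subset\mathfrak a$. All immersed arcs in $\mathcal C$ are regularly homotopic. So all $\omega_h$ lie in one formal class on $I\times\Sigma$, which we call the *model class*.

**Lemma 2.2.** *For each sign $\varepsilon$ there are an immersion $h:I\to\mathcal C$ and a map $g:I\to\mathfrak a$ with the following properties:*

* *$(\omega_h,\theta_{g(s)})$ is a SHS, with Reeb field $\nu(s)\in\mathfrak a$;*
* *$g=\varepsilon h$ near the right end of $I$, and $g=-\varepsilon h$ near the left end;*
* *$\langle h(s),\nu(s)\rangle$ vanishes only at $s=0$, and it changes sign there.*

*Proof.* Let $h$ be a round circle in $\mathcal C$, parametrized by the angle. Let $e(s)$ be its unit normal with $\theta_e\wedge\omega_h^{d+1}>0$, and put $\rho=\langle h,e\rangle$. Then $e''=-e$ and $h=\rho e+\rho'e'$.

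The origin lies outside the circle, so $\rho$ has two simple zeros, with slopes of opposite signs. Take the one whose slope has sign $\varepsilon$, shift it to $s=0$, and restrict to a small interval around it. Choose a smooth function $q>0$ equal to $|\rho|$ near the ends, and set $g=qe+q'e'$. Then $\langle g,e\rangle=q>0$, and $g'=(q+q'')e'$ is orthogonal to $e$. Thus we have a SHS with $\nu=e/q$ and $\langle h,\nu\rangle=\rho/q$. Finally reparametrize the interval. ∎

**Example 2.3.** Write $T^*B=(\Gamma\backslash G)\times_K\mathfrak p$, and let $h$ parametrize an arc of the unit circle in $\mathcal C$. Then $(s,xK_0)\mapsto[x,h(s)]$ embeds $I\times\Sigma$ in the unit cotangent bundle $S^*B$ and pulls back the Liouville form to $\theta_{h(s)}$. So the contact structure of $S^*B$ induces the model class.

## 3 Invariant hypersurfaces

Let $(\omega,\lambda)$ be a SHS on $M$ with $\omega=d\mu$.

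**Definition.** A smooth map $\iota:\Sigma\to M$ is *admissible* if
$$\iota^*\omega=d\theta_h,\qquad\iota^*\lambda=\theta_g,\qquad d\iota(\nu)=R \tag{3}$$
for some $h,g,\nu\in\mathfrak a$ such that $h$ and $\nu$ are regular and $g,h$ are linearly independent. A *sheet* is a hypersurface $S$ that separates $M$ and is the image of an admissible embedding. Its *action* is $\mathcal A(S):=\langle h,\nu\rangle$. A *wall* is a sheet of action zero.

By (Av) and ergodicity, $\mathcal A(S)$ is the integral of $\mu(R)$ against the unique smooth $R$-invariant probability measure on $S$. So it does not depend on $\iota$.

Equations (3) imply $\langle g,\nu\rangle=1$. Hence, by (R1), a solution of (3) with $h$ regular and $\langle h,\nu\rangle=0$ is automatically admissible.

### 3.1 First integrals

Define an endomorphism $N$ of $\xi=\ker\lambda$ by $d\lambda=\omega(N\cdot,\cdot)$. It is self-adjoint for $\omega$ and invariant under the Reeb flow. Its spectral subspaces for disjoint parts of the spectrum are orthogonal for both $\omega$ and $d\lambda$.

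For an admissible map put
$$f_\gamma:=\frac{\langle g,\gamma\rangle}{\langle h,\gamma\rangle}.$$
These four numbers are distinct, because $g$ and $h$ are linearly independent.

**Lemma 3.1.** *Let $\iota$ be an admissible immersion. Then $N=f_\gamma$ on $d\iota(E_\gamma)$. On the plane $E_0\subset\xi$ that is $\omega$-orthogonal to $d\iota(E)$, the map $N$ is multiplication by a constant $f_0$.*

*Proof.* We suppress $d\iota$. Let $Y$ span $g^\perp\subset\mathfrak a$. Then $V=\mathbb RY\oplus E$ is a hyperplane in $\xi$, and $i_Y\omega$ and $i_Yd\lambda$ both vanish on it. So $V$ is the $\omega$-orthogonal of $Y$, and $N(V)\subset V$.

By (2) we have $Nu=f_\gamma u+\ell(u)Y$ for $u\in E_\gamma$, where $\ell$ is a continuous $R$-invariant section of $E^*$. As $\nu$ is regular, each $\mathfrak g_\gamma$ is contracted in one time direction, so $\ell=0$. Therefore $E$ and $E_0$ are $N$-invariant. A self-adjoint map of a symplectic plane is a scalar, and this scalar is constant by ergodicity. ∎

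Note that $Y\in E_0$, and that at most one of the numbers $f_\gamma$ equals $f_0$.

Choose a root $\alpha$ with $f_\alpha\ne f_0$. Near $\iota(\Sigma)$, the eigenvalues of $N$ close to $f_\alpha$ define a smooth spectral subbundle $\hat E_\alpha\subset\xi$, which equals $E_\alpha$ along $\iota$. Their mean
$$F:=\operatorname{tr}(N|_{\hat E_\alpha})/\dim E_\alpha$$
is a smooth first integral of $R$.

**Lemma 3.2.** *The differential $dF$ vanishes nowhere on $\iota(\Sigma)$. Hence $\iota$ is a finite covering of a closed cooriented hypersurface, which is a component of $\{F=f_\alpha\}$.*

*Proof.* Put $\eta=d\lambda-F\omega$, so that $d\eta=-dF\wedge\omega$. Let $u_1,v_1,\dots,u_m,v_m$ be a local symplectic frame of $\hat E_\alpha$, and let $z$ be a section of the $\omega$-orthogonal complement of $\hat E_\alpha$ in $\xi$.

We have $\sum_j\eta(u_j,v_j)=0$ and $\eta(z,u_j)=\eta(z,v_j)=0$ identically. Moreover $\hat E_\alpha\subset\ker\eta$ along $\iota$. So along $\iota$ the formula for the exterior derivative reduces to
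$$m\,dF(z)=-\sum_jd\eta(z,u_j,v_j)=\sum_j\eta([u_j,v_j],z).$$

By (1) and (R3), the bracket $[u_j,v_j]$ is congruent modulo $E_\alpha$ to a multiple of $\alpha\in\mathfrak a$. Since $\theta_h([u_j,v_j])=-\omega(u_j,v_j)=-1$, this multiple is $-\alpha/\langle h,\alpha\rangle$. As $\alpha\in\mathbb R\nu\oplus\mathbb RY$, we get
$$dF(z)=\frac{f_\alpha-f_0}{\langle h,\alpha\rangle}\,\omega(\alpha,z).$$
By (R1), $\alpha$ is not a multiple of $\nu$. So the right side is nonzero for some $z\in E_0$. ∎

The spectrum of $N$ is constant along every sheet. Together with Lemma 3.2, this shows that the intersection of two sheets is open and closed in each of them. Thus *two sheets are equal or disjoint*.

### 3.2 Persistence of sheets

From now on $(\omega_t,\lambda_t)_{t\in[0,1]}$ is a stable homotopy of exact SHS. By Hodge theory we can choose primitives $\mu_t$ of $\omega_t$ depending smoothly on $t$.

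Let $S$ be a sheet at time $t_0$. The function $F$ is then defined and smooth near $S\times\{t_0\}$ in $M\times[0,1]$. By Lemma 3.2, a neighbourhood of $S\times\{t_0\}$ is filled by the hypersurfaces $S_{c,t}=\{F_t=c\}$, which are graphs over $S$ depending smoothly on $(c,t)$.

**Proposition 3.3.** *For $(c,t)$ near $(f_\alpha,t_0)$ the hypersurface $S_{c,t}$ is a sheet of $(\omega_t,\lambda_t)$, and its action depends continuously on $(c,t)$.*

*Proof.* Define $X_t\in\ker\lambda_t$ by $i_{X_t}\omega_t=-dF_t$. The Reeb flow preserves $\omega_t$, $\lambda_t$ and $F_t$, so $[R_t,X_t]=0$. The two fields are tangent to $S_{c,t}$ and span the kernel of $\omega_t|_{S_{c,t}}$.

On $S$ the field $X_{t_0}$ is a multiple of $Y$, and the factor is constant by ergodicity. So $R_{t_0}$ and $X_{t_0}$ generate the Weyl chamber flow on $S$. Theorem 2.1 now gives a diffeomorphism $\iota':\Sigma\to S_{c,t}$ under which $R_t,X_t$ correspond to a basis $\nu',Y'$ of $\mathfrak a$. Hyperbolicity on the normal bundle of the orbits is an open condition, so $\nu'$ is regular.

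The form $\iota'^*\lambda_t$ is invariant under $\nu'$, hence vanishes on $E$. It takes the values $1$ on $\nu'$ and $0$ on $Y'$. So it equals $\theta_{g'}$ for some $g'$.

The form $\iota'^*\omega_t$ is closed with kernel $\mathfrak a$, hence $A$-invariant. Its coefficient on a pair of vectors from $\mathfrak g_\gamma$ and $\mathfrak g_\delta$ is a bounded function on $\Gamma\backslash G$ that transforms under $A$ by the real character $\gamma+\delta$. It vanishes if $\gamma+\delta\ne0$, and otherwise it is constant by ergodicity. By (Av), $\iota'^*\omega_t=d\theta_{h'}$, and $h'$ is regular.

If $g'$ were a multiple of $h'$, the proof of Lemma 3.1 would give an eigenvalue of $N$ of multiplicity at least $2d$. There is no such eigenvalue on $S$, hence none nearby. So $\iota'$ is admissible. Being isotopic to $S$, the hypersurface $S_{c,t}$ separates $M$.

Finally, dividing $\lambda_t\wedge\omega_t^{d+1}$ by $dF_t$ gives invariant volume forms on the $S_{c,t}$ that depend smoothly on $(c,t)$. The action is the mean of $\mu_t(R_t)$ with respect to these forms, so it is continuous. ∎

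Let $\mathcal S$ be the set of pairs $(S,t)$ with $S$ a sheet at time $t$. Distinct sheets at the same time are disjoint and compact. So the charts $(c,t)$ make $\mathcal S$ a Hausdorff smooth surface, with a submersion $t:\mathcal S\to[0,1]$ and a continuous function $\mathcal A:\mathcal S\to\mathbb R$.

## 4 Compactness of the space of walls

**Theorem 4.1.** *The set $\mathcal A^{-1}(0)\subset\mathcal S$ is compact.*

*Proof.* Let $S_k=\iota_k(\Sigma)$ be walls at times $t_k\to t_\infty$, with parameters $h_k,g_k,\nu_k$. Fix a Riemannian metric on $M$. The letters $C,c$ denote positive constants independent of $k$, and we often omit the index $k$. We regard $\iota_k$ also as a map on $\Gamma\backslash G$, and write $L_x:\mathfrak g\to TM$ for its differential at $x$.

**Step 1. Bounds on the parameters.** The numbers $|\langle\nu,\gamma\rangle|$ are exponential growth rates of the linearized Reeb flow, so they are bounded by the $C^1$-norm of $R_t$. The numbers $f_\gamma$ are eigenvalues of $N_t$. Hence $|\nu|\le C$ and $|f_\gamma|\le C$.

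From $\langle h,\nu\rangle=0$ and $\langle g,\nu\rangle=1$ we get
$$|h\wedge g|=|h|/|\nu|\ge c|h|. \tag{4}$$
Let $\gamma_1,\gamma_2$ be the simple roots of the chamber containing $h$, and put $x_i=\langle h,\gamma_i\rangle>0$. Then
$$c\max(x_1,x_2)\le|h\wedge g|\le Cx_1x_2|f_{\gamma_1}-f_{\gamma_2}|\le Cx_1x_2 .$$
So $x_1,x_2\ge c$, and therefore $|\langle h,\gamma\rangle|\ge c$ for all roots $\gamma$.

For an upper bound on $h$ we use that $S_k$ bounds a region in $M$. By Stokes' theorem, the integral of $\mu_t\wedge\lambda_t\wedge\omega_t^d$ over $S_k$ is bounded independently of $k$. By (2) and (Av), its absolute value is a fixed positive multiple of
$$|h\wedge g|\prod|\langle h,\gamma\rangle|^{\dim\mathfrak g_\gamma},$$
where the product runs over the four pairs of roots. With (4) this gives $|h|\le C$. Then $|g|\le C$, because the $f_\gamma$ are bounded.

After passing to a subsequence, $h_k,g_k,\nu_k$ and the eigenvalues $f_{0,k}$ converge. The limit of $h_k$ is regular, and the relations $\langle h,\nu\rangle=0$ and $\langle g,\nu\rangle=1$ persist. Hence the four limits of the $f_\gamma$ are distinct. By (R2) there is a base $\{\alpha,\beta\}$ such that the limits of $f_\alpha$ and $f_\beta$ differ from that of $f_0$. Put
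$$D:=E_\alpha\oplus E_\beta\subset\mathfrak g .$$

Discard finitely many $k$, and let $\mathcal K$ be the closure of $\bigcup_kS_k\times\{t_k\}$ in $M\times[0,1]$. On a neighbourhood $\mathcal U$ of $\mathcal K$ we have smooth spectral subbundles $\hat E_\alpha,\hat E_\beta$ of $N_t$, with spectral projections $P_\alpha,P_\beta$. Extend these projections by zero on $R_t$, and put
$$\hat D=\hat E_\alpha\oplus\hat E_\beta,\qquad P=P_\alpha+P_\beta .$$
The tensors and the connection defined next are smooth on $\mathcal U$ and independent of $k$. So they obey uniform bounds on $\mathcal K$. All vector fields below are tangent to the slices $M\times\{t\}$.

**Step 2. An ambient Killing form.** For sections $u,v$ of $\hat E_\alpha$ and $w$ of $\hat E_\beta$ set
$$\Phi(u,v)w:=P_\beta\bigl[u,(1-P)[v,w]\bigr].$$
In each bracket, both entries are annihilated by the projection that follows. So $\Phi$ is a tensor.

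Along $S_k$ all the fields involved are tangent to $S_k$, and we can compute $\Phi$ from (1). Write $u=u_++u_-$ with $u_\pm\in\mathfrak g_{\pm\alpha}$, and likewise for $v$. Since $\alpha-\beta$ is not a root, the Jacobi identity gives
$$\Phi(u,v)=\operatorname{ad}[u_-,v_+]\ \text{ on }\mathfrak g_\beta,\qquad\Phi(u,v)=\operatorname{ad}[u_+,v_-]\ \text{ on }\mathfrak g_{-\beta}.$$
Elements of $\mathfrak k_0$ act with trace zero on root spaces. So (R3) yields
$$\operatorname{tr}\Phi(u,v)=-\langle\alpha,\beta\rangle\dim\mathfrak g_\beta\cdot\kappa(u,v).$$

Dividing by this nonzero constant and symmetrizing, we get a symmetric form on $\hat E_\alpha$. Exchanging $\alpha$ and $\beta$ gives one on $\hat E_\beta$. Their orthogonal sum is a smooth symmetric form $b$ on $\hat D$ that *equals $\kappa$ along every $S_k$*.

Define $J\in\operatorname{End}(\hat D)$ by $b=\omega(J\cdot,\cdot)$. By (2), along $S_k$ we have $J=-1/\langle h_k,\gamma\rangle$ on $\mathfrak g_\gamma$ for $\gamma\in\{\pm\alpha,\pm\beta\}$. Step 1 shows that $|\det J|\ge c$ on $\mathcal K$. So $b$ is nondegenerate after shrinking $\mathcal U$.

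Moreover, along $S_k$ the projection of $E_\gamma$ onto $\mathfrak g_\gamma$ equals $\frac12(1-\langle h_k,\gamma\rangle J)$. It is therefore uniformly bounded in the metric of $M$.

**Step 3. An ambient connection.** The Koszul formula gives a unique partial connection $\nabla$ on $\hat D$, differentiating in the directions of $\hat D$, such that
$$\nabla b=0,\qquad\nabla_uv-\nabla_vu=P[u,v].$$
Along $S_k$, the operator $(u,v)\mapsto u\cdot v$ from (1) has both properties, because $[D,D]\subset\mathfrak k_0\oplus\mathfrak a\oplus E_{\alpha+\beta}$ has no component in $D$. So it equals $\nabla$. This means:

$(*)$ For $Y,Z\in D$, the field $s\mapsto L_{x\exp sY}Z$ is $\nabla$-parallel along the curve $s\mapsto\iota_k(x\exp sY)$.

On the bundle $\hat D^{\oplus r}\to\mathcal U$, let $V_i$ be the vector field whose value at $(z_1,\dots,z_r)$ is the horizontal lift of $z_i$. By $(*)$, for any $Y_1,\dots,Y_r\in D$ the map
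$$\hat\iota_k:\Gamma\backslash G\to\hat D^{\oplus r},\qquad x\mapsto(L_xY_1,\dots,L_xY_r) \tag{5}$$
carries $Y_i$ to $V_i$.

Take $r=3$. The projection of $[V_1,[V_2,V_3]]$ to $TM$ is a smooth function of $(z_1,z_2,z_3)$. It is homogeneous of degree one in each $z_i$, because rescaling $z_i$ rescales $V_i$ and preserves the other two fields. Hence
$$\bigl|L_x[Y_1,[Y_2,Y_3]]\bigr|\le C\,|L_xY_1|\,|L_xY_2|\,|L_xY_3|,\qquad Y_i\in D. \tag{6}$$

**Step 4. A pointwise bound modulo $A$.** We claim that *for each $k$ and $x$ there is $a\in A$ with $\|L_x\circ\operatorname{Ad}(a)|_D\|\le C$.*

Let $\ell_\pm$ and $\Lambda_\pm$ be the least and the largest singular value of $L_x$ on $\mathfrak g_{\pm\alpha}$. Choose unit vectors $u\in\mathfrak g_\alpha$ and $v\in\mathfrak g_{-\alpha}$ realizing $\ell_+$ and $\ell_-$. Applying (6) and (R3) to $[u,[u,v]]\in\mathfrak g_\alpha$ gives $c\ell_+\le C\ell_+^2\ell_-$. Thus
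$$\ell_+\ell_-\ge c .$$

Next let $u\in\mathfrak g_\alpha$ be a unit vector realizing $\Lambda_+$. Since $b$ is nondegenerate on the compact set $\mathcal K$, there is a unit vector $z\in\hat E_\alpha$ with $b(z,L_xu)\ge c\Lambda_+$. Write its $\mathfrak g_{-\alpha}$-component as $L_xv$. By Step 2 we have $|L_xv|\le C$, so $|v|\le C/\ell_-$. Therefore
$$c\Lambda_+\le b(z,L_xu)=\kappa(v,u)\le C/\ell_- .$$
In the same way $\Lambda_-\le C/\ell_+$. It follows that $\Lambda_+\Lambda_-\le C$.

Now choose $a$ such that $\operatorname{Ad}(a)$ equals $1/\Lambda_+$ on $\mathfrak g_\alpha$, and hence $\Lambda_+$ on $\mathfrak g_{-\alpha}$. As $\alpha$ and $\beta$ are linearly independent, we can impose the corresponding condition for $\beta$ at the same time. This proves the claim.

**Step 5. A global bound modulo $A$.** Call a path in $\Gamma\backslash G$ *horizontal* if it is a finite concatenation of arcs $s\mapsto x\exp sY$ with $Y\in D$. By (R2), any two points are joined by such a path. Measure its length after mapping it to $M$ by $\iota_k$, and let $\operatorname{dist}_k$ be the resulting pseudo-distance. Parallel transport over $\mathcal K$ changes norms at a bounded rate, so $(*)$ gives
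$$|L_yZ|\le e^{C\operatorname{dist}_k(x,y)}\,|L_xZ|,\qquad Z\in D. \tag{7}$$

We claim that *every $\operatorname{dist}_k$-ball of radius 1 contains a set of Haar measure at least $c$.*

Fix a basis $Y_1,\dots,Y_r$ of $D$ and put $m=\dim G$. Since $D$ generates $\mathfrak g$, there are indices $i_1,\dots,i_m$ such that
$$\psi(s):=\exp(s_1Y_{i_1})\cdots\exp(s_mY_{i_m})$$
is a local diffeomorphism at some $s\in\mathbb R^m$. By analyticity this holds on a dense set. So $\mathcal B:=\psi([-\delta,\delta]^m)$ has nonempty interior for every $\delta>0$.

Given $x$, take $a$ from Step 4. The point $xa\psi(s)a^{-1}$ is reached from $x$ by a horizontal path with velocities $\pm\operatorname{Ad}(a)Y_i$, in total time at most $m\delta$. By Step 4 and (7), the speed of this path is at most $C$ as long as the length travelled is at most 1. So for a small $\delta$, independent of $k$ and $x$, the unit ball around $x$ contains $xa\mathcal Ba^{-1}$.

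Right translations preserve Haar measure, so this set has the same measure as $(xa)\mathcal B$. That measure is at least $c$, because $\Gamma\backslash G$ is compact. The claim follows.

Consequently there are at most $1/c$ pairwise disjoint unit balls. Since $\operatorname{dist}_k$ is a path distance, its diameter is at most $C$.

Now apply Step 4 at one point and use (7). We get $a_k\in A$ with $\|L_y\circ\operatorname{Ad}(a_k)|_D\|\le C$ for *all* $y$. Replace $\iota_k$ by $x\mapsto\iota_k(xa_k^{-1})$. This changes neither $S_k$ nor its parameters, and we now have
$$\|L_y|_D\|\le C\quad\text{for all }y\text{ and }k. \tag{8}$$

**Step 6. Convergence.** Form the maps (5) with the basis $Y_1,\dots,Y_r$. By (8), they take values in a fixed compact subset of $\hat D^{\oplus r}$. Cut off the fields $V_i$ outside a neighbourhood of this subset, and denote their flows by $\phi^i$. Then
$$\hat\iota_k(x\psi(s))=\phi^{i_m}_{s_m}\circ\dots\circ\phi^{i_1}_{s_1}\bigl(\hat\iota_k(x)\bigr).$$
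The right side depends on $k$ only through the point $\hat\iota_k(x)$.

Finitely many charts of the form $s\mapsto x\psi(s)$ cover $\Gamma\backslash G$. So a subsequence of $\iota_k$ converges in $C^\infty$ to a map $\iota:\Sigma\to M$. It satisfies (3) at time $t_\infty$ with the limit parameters, and hence is admissible.

**Step 7. The limit is an immersion.** Now let $L$ denote the differential of the limit, and let $Y$ span $g^\perp\subset\mathfrak a$. By (3),
$$\ker d\iota\subset\ker d\theta_h\cap\ker\theta_g=\mathbb RY .$$
In particular $L_x:D\to\hat D$ is an isomorphism onto the fibre. Passing to the limit in $(*)$ gives
$$\iota(x\exp Z)=\operatorname{Exp}(L_xZ)\qquad\text{for small }Z\in D,$$
where $\operatorname{Exp}$ is the exponential map of $\nabla$.

Suppose that $L_xY=0$ at some $x$. Then the curve $s\mapsto L_{x\exp sY}Z$ in $\hat D$ has vertical velocity at $s=0$. This velocity is $L_xZ'$ for some $Z'\in D$. So the differential of
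$$(s,Z)\mapsto\iota(x\exp(sY)\exp Z)=\operatorname{Exp}(L_{x\exp sY}Z)$$
at $(0,Z)$ annihilates $(1,-Z')$. For small $Z$, the map $(s,Z)\mapsto x\exp(sY)\exp(Z)K_0$ is an immersion into $\Sigma$. Hence $d\iota$ has a kernel at $x\exp Z$ as well.

Thus the set $\{x:L_xY=0\}$ is invariant under $\exp Z$ for all small $Z\in D$, and so under $G$. If it were nonempty, $\iota$ would be constant along the ergodic flow of $Y$, hence constant. This contradicts $d\iota(\nu)=R$.

**Step 8. The limit is a wall.** By Lemma 3.2, $\iota$ is a finite covering of a closed cooriented hypersurface $S$. In a tubular neighbourhood $S\times\mathbb R$, write $\iota_k=(\pi_k,\tau_k)$. For large $k$, the map $\pi_k$ is a covering of the same degree as $\iota$.

Since $\iota_k$ is injective, $\tau_k$ orders each fibre of $\pi_k$, and so the covering is trivial. As $\Sigma$ is connected, the degree is one. Therefore $\iota$ is an embedding and $S$ is isotopic to $S_k$. So $S$ is a wall, and $(S_k,t_k)\to(S,t_\infty)$ in $\mathcal S$. ∎

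## 5 A stable homotopy invariant

### 5.1 Counting walls

Apply Sections 3 and 4 to a constant homotopy. The sheets of an exact SHS then form a 1-manifold on which $\mathcal A$ has compact zero set. Choose a compact 1-dimensional submanifold $\mathcal J$ containing all the zeros in its interior, and define
$$w_\Gamma(\omega,\lambda):=\#\{S\in\partial\mathcal J:\mathcal A(S)>0\}\mod2 .$$

This does not depend on $\mathcal J$. Indeed, any two choices lie in the interior of a third. If $\mathcal J\subset\operatorname{int}\mathcal J'$, then $\mathcal A$ has constant sign on each component of $\mathcal J'\setminus\operatorname{int}\mathcal J$, so each component has an even number of boundary points with $\mathcal A>0$.

When there are finitely many walls, $w_\Gamma$ is the parity of the number of walls at which the action changes sign.

**Theorem 5.1.** *The number $w_\Gamma$ is invariant under stable homotopies of exact SHS and under diffeomorphisms. It vanishes for contact SHS.*

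*Proof.* Consider a stable homotopy, and choose $\mathcal J$ at time $t_0$. Flowing along a lift of $\partial_t$ to $\mathcal S$ moves $\mathcal J$ to submanifolds $\mathcal J_t$ at nearby times. For $t$ near $t_0$, the signs of $\mathcal A$ on $\partial\mathcal J_t$ are unchanged, and by Theorem 4.1 all walls at time $t$ lie in the interior of $\mathcal J_t$. So $w_\Gamma(\omega_t,\lambda_t)$ is locally constant in $t$.

Invariance under diffeomorphisms is clear from the definition. A contact SHS has $N=\pm1$, so by Lemma 3.1 it has no sheets. ∎

### 5.2 Proof of Theorem 1.4

We use that $H^1(\Sigma;\mathbb R)=0$. This holds because $\pi_1(\Gamma\backslash G)$ is a lattice in the universal cover of $G$, which has property (T) [BHV].

(a) Since $w_\Gamma\ne0$, there is a wall. On it the Reeb flow preserves a smooth measure and has positive Lyapunov exponents. So its entropy is positive by Pesin's formula.

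(b) If $\mathcal A$ were locally constant, we could take $\mathcal J=\mathcal A^{-1}(0)$ and obtain $w_\Gamma=0$. So there is a sheet $S$ near which $\mathcal A$ is not constant. The Weyl chamber flow on $S$ has a compact orbit $T$ [Mos].

The holonomy of $T$ along a regular period is hyperbolic, so its fixed point continues uniquely and smoothly to the nearby sheets $S_c$. The holonomies along the other periods commute with this one, and therefore fix the same point. We obtain a smooth family of tori $T_c\subset S_c$, on which $R$ is linear with rotation vector $\rho_c\in H_1(T^2;\mathbb R)$.

The forms $\lambda$ and $\mu$ are closed on $T_c$, and
$$[\lambda|_{T_c}](\rho_c)=1,\qquad[\mu|_{T_c}](\rho_c)=\mathcal A(S_c).$$
The second equation holds because $\mu|_{S_c}-\theta_h$ is exact. Since $i_Rd\lambda=i_Rd\mu=0$, the $c$-derivatives of both classes annihilate $\rho_c$.

If the direction of $\rho_c$ were constant, the first equation would make $\rho_c$ constant, and the second would make $\mathcal A$ constant. So the direction varies, and it is rational for infinitely many $c$.

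(c) Such an embedding would make a wall $S$ a closed coisotropic submanifold of $\mathbb R^{2n}$, with characteristic distribution $\mathfrak a$. It is stable in the sense of [Gi], with stabilizing forms $\theta_h$ and $\theta_g$.

By Ginzburg's theorem [Gi], every closed stable coisotropic submanifold of $\mathbb R^{2n}$ contains a leafwise loop of nonzero Maslov index. Up to sign, this index is the mean index of the symplectic path given by a frame of $\mathfrak a$ along the loop and by the linearized holonomy on $TS/\mathfrak a$.

In our case the path preserves the Lagrangian subbundle $\mathfrak a\oplus\bigoplus_{\gamma>0}\mathfrak g_\gamma$ of $T\mathbb R^{2n}|_S$. So its mean index is the value of the Maslov class of this subbundle on the loop. That class vanishes because $H^1(S;\mathbb R)=0$, a contradiction. ∎

## 6 Construction of exotic structures

### 6.1 Inserting walls

We use the existence theorem of Borman, Eliashberg and Murphy [BEM, Theorem 1.1]: an almost contact structure that is a contact structure near a closed set is homotopic, relative to that set, to a contact structure.

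**Proposition 6.1.** *Let $\Gamma_1,\dots,\Gamma_l\subset G$ be torsion free cocompact lattices such that the manifolds $\Sigma_j=\Sigma_{\Gamma_j}$ are pairwise non-diffeomorphic. Suppose that $M$ contains disjoint collars $I\times\Sigma_j$, each of which separates $M$, and that a formal class on $M$ restricts to the model class on each collar.*

*Then this formal class contains an exact SHS with $w_{\Gamma_j}=1$ for all $j$, and with $w_\Gamma=0$ whenever $\Sigma_\Gamma$ is diffeomorphic to none of the $\Sigma_j$.*

*Proof.* The components of the complement of the collars are the vertices of a tree whose edges are the collars. Give these components signs so that neighbours have opposite signs.

On each collar take the SHS of Lemma 2.2 whose signs at the two ends match. Extend it to a pair $(\omega_0,\lambda_0)$ on $M$, with $\omega_0$ an almost contact structure in the given class and $\lambda_0\wedge\omega_0^{n-1}>0$. We arrange that $d\lambda_0=\varepsilon\omega_0$ near the boundary of each component of sign $\varepsilon$.

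On such a component apply [BEM] to $(\varepsilon\omega_0,\lambda_0)$. This gives a contact form $\lambda$, equal to $\lambda_0$ near the boundary, with $(d\lambda,\lambda)$ homotopic to $(\varepsilon\omega_0,\lambda_0)$ relative to the boundary. Set $\omega=\varepsilon\,d\lambda$ there.

The result is a SHS on $M$ in the given formal class. It is exact, because the primitives $\varepsilon\lambda$ on the components and $\theta_{h(s)}$ on the collars fit together.

Outside the collars we have $N=\pm1$, so every wall lies in a collar. There $s$ is a first integral, so by ergodicity the wall is a slice $\{s\}\times\Sigma_j$. On this slice $\mu(R)=\langle h(s),\nu(s)\rangle$, so $s=0$. Conversely, the slices near $s=0$ are sheets for $\Gamma_j$, and their action changes sign at $s=0$. ∎

### 6.2 Proof of Theorem 1.2

Take $\mathfrak g=\mathfrak{so}(2,p)$ and the collar $I\times\Sigma\subset S^*B$ of Example 2.3. The projection $\Sigma\to B$ has connected fibres. So $\pi_1(S^*B)=\Gamma$ is generated by finitely many loops in a parallel copy of $\Sigma$ outside the collar.

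Approximate these loops by disjoint isotropic circles, and perform contact surgery on them [We]. We obtain a closed simply connected contact manifold $M$ of dimension $4p-1$ that contains the collar. The collar separates, because $M$ is simply connected. Proposition 6.1 gives an exact SHS with $w_\Gamma=1$ in the formal class of the contact structure, and Theorem 5.1 completes the proof. ∎

### 6.3 Proof of Theorem 1.1

It remains to place collars inside a ball.

**Lemma 6.2.** *Let $B$ be a closed connected 10-manifold with a stable framing. Then there is an embedding $B\times D^9\hookrightarrow\mathbb R^{19}$ that induces this stable framing.*

*Proof.* The Kervaire invariant vanishes in dimension 10, so $B$ is framed cobordant to a homotopy sphere $\Theta$ [Ke, KM]. Hence $B'=B\#(-\Theta)$ bounds a framed 11-manifold $W$. By framed surgery we make $W$ simply connected.

As $\partial W$ is connected, the handles of index 0 and 1 relative to $\partial W$ can be eliminated [Wa]. Dually, $W$ has a spine of dimension at most 9.

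By Hirsch's immersion theorem, the framing of $W$ is induced by an immersion $W\times D^8\to\mathbb R^{19}$. Since $2\cdot9<19$, we may assume that this immersion is injective on the spine, and hence on a neighbourhood of it. Shrink $W\times D^8$ into that neighbourhood and restrict to a collar of $\partial W$. This embeds $B'\times D^9$ with the required framing.

Every homotopy 10-sphere embeds in $\mathbb R^{19}$ with trivial normal bundle [HLS]. The framed connected sum of the two embeddings is an embedding of $B'\#\Theta\cong B$ with trivialized normal bundle. It induces the given stable framing outside a disc, and hence everywhere up to homotopy, because $\pi_{10}(SO)=0$. ∎

Now let $G=SO(5,\mathbb C)$. Then $K=SO(5)$, the group $K_0$ is a maximal torus of $K$, and $\dim B=10$.

**Lemma 6.3.** *There is a torsion free cocompact lattice $\Gamma_0\subset G$ with the following property. For every subgroup $\Gamma\subset\Gamma_0$ of finite index, $I\times\Sigma_\Gamma$ embeds in $\mathbb R^{19}$ so that a constant almost contact structure induces the model class.*

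*Proof.* Extending the structure group of the principal $K$-bundle $\Gamma\backslash G\to B$ to $G$ gives a flat bundle. A flat bundle over a finite complex, with connected complex semisimple structure group, becomes trivial on a finite cover. This is the theorem of Deligne and Sullivan [DS]; for the form used here see [CMP, Lemma 2.2]. The inclusion $K\subset G$ is a homotopy equivalence. So the $K$-bundle is trivial for some lattice $\Gamma_0$, and hence for all its subgroups $\Gamma$ of finite index.

A trivialization gives a coframe $e^1,\dots,e^{10}$ on $B$. It identifies $S^*B$ with $B\times S^9$, and the collar of Example 2.3 with $B\times(I\times K/K_0)$. This collar lies in $B\times D^9$ for a disc $D^9\subset S^9$. Embed $B\times D^9$ in $\mathbb R^{19}$ by Lemma 6.2, using the framing dual to the $e^i$.

Because $SO(19)/U(9)=SO(20)/U(10)$, formal classes on $B\times D^9$ correspond to homotopy classes of complex structures on
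$$T(B\times D^9)\oplus\mathbb R=T(T^*B)|_{B\times D^9}$$
compatible with the orientation. The contact structure corresponds to the canonical symplectic form $\sum dp_i\wedge e^i+\sum p_i\,de^i$.

Scaling the second sum to zero keeps this form nondegenerate and makes it constant in the coframe $(e^i,dp_i)$. By Lemma 6.2, the corresponding framing is homotopic to the one induced from $\mathbb R^{19}\oplus\mathbb R$. So the contact structure is homotopic to a constant almost contact structure. ∎

*Proof of Theorem 1.1.* By residual finiteness, there is a strictly decreasing sequence $\Gamma_1\supset\Gamma_2\supset\cdots$ of subgroups of finite index in $\Gamma_0$. They have different covolumes, so by Mostow rigidity [Mos] they are pairwise non-isomorphic. The space $G/K_0$ is homotopy equivalent to the flag manifold $K/K_0$, which is simply connected. So $\pi_1(\Sigma_{\Gamma_j})=\Gamma_j$, and the manifolds $\Sigma_{\Gamma_j}$ are pairwise non-diffeomorphic.

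Fix a formal class on $M$, and let $Q\subset\{1,2,\dots\}$ be a finite nonempty set. By Lemma 6.3, we can embed the collars $I\times\Sigma_{\Gamma_j}$, $j\in Q$, in disjoint balls of $M$. Each collar separates $M$. On a ball every almost contact structure is homotopic to a constant one, so the formal class restricts to the model class on each collar.

Proposition 6.1 gives an exact SHS in this formal class with
$$w_{\Gamma_j}=1\iff j\in Q .$$
By Theorem 5.1, it is not stably homotopic to a contact SHS, and different sets $Q$ give structures that are not stably homotopic, even after applying a diffeomorphism. ∎
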